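# Complexity of Equilibria in First-Price Auctions with a Constant Number of Bids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the complexity of approximate Bayesian Nash equilibria in first-price auctions with independent common priors, uniform tie-breaking and a bid space of sufficiently large constant size. When the error is given in binary, the problem is PPAD-complete with eleven bids. On the other hand, it has a fully polynomial-time approximation scheme (FPTAS) for every fixed number of bids and any number of asymmetric bidders. The exponentially small error in the hardness result is therefore necessary, unless PPAD can be solved in polynomial time.

## 1 Introduction

In the standard first-price auction, bidders draw private values independently from publicly known distributions. The highest bid wins and is paid, and ties are broken uniformly at random. With continuous values and finitely many bids, a monotone pure Bayesian Nash equilibrium (BNE) always exists [Ath01].

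Filos-Ratsikas, Giannakopoulos, Hollender, Lazos and Poças [FGH+21] asked how hard it is to find one. The question is still listed as open in [CCC+26]. PPAD-hardness has been proved for three modifications of the model:

- subjective priors [FGH+21];
- a tie-breaking rule chosen by the reduction, by Chen and Peng [CP23];
- correlated priors [CCC+26].

All three reductions use many bidders and a constant number of bids. In each of them, the modification is what lets a bidder respond to a few chosen opponents. This paper treats the same regime in the unmodified auction.

### 1.1 Our results

**Theorem 1.1 (Computational hardness).** *Given a first-price auction with independent common priors and uniform tie-breaking, and $\epsilon>0$ in binary, it is PPAD-complete to find an $\epsilon$-approximate BNE. This holds even with eleven bids and piecewise-constant densities with at most thirteen nonzero pieces.*

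The hard instances have $n$ bidders and $\epsilon=2^{-\mathrm{poly}(n)}$. Our second result shows that inverse-polynomial error is tractable.

**Theorem 1.2 (FPTAS).** *In a first-price auction with $n$ bidders, $m+1$ bids, independent common priors and uniform tie-breaking, an $\epsilon$-approximate BNE can be found in time $(nm/\epsilon)^{O(m)}$ times a polynomial in the input length.*

Both theorems hold for ex-ante and for interim approximation. Chen and Peng proved that their tie-breaking rules make the problem PPAD-hard with three bids and $\epsilon=1/\mathrm{poly}(n)$. By Theorem 1.2, that statement cannot extend to the uniform rule unless PPAD is easy. By Theorem 1.1, hardness does extend once the error is exponentially small.

We have not optimized constants, and the constant in the exponent of Theorem 1.2 is large. Our results do not address high precision with at most ten bids, or inverse-polynomial precision with polynomially many bids.

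### 1.2 Related work

**First-price auction.** The closest work is [CP23]. Besides the hardness result above, it gives a PTAS for uniform tie-breaking whose dependence on $1/\epsilon$ is exponential even for a fixed bid space. We borrow two ideas from its reduction: fixing the bids of most types in advance, and linearizing the remaining jump points.

A polynomial-time algorithm at high precision is known when the numbers of bidders and bids are both fixed [FGH+21]. One is also known when the values are identically distributed [FGHK26]. Theorem 1.2 requires neither symmetry nor a bound on the number of bidders.

**Equilibrium computation.** An auction with few bids resembles an anonymous game with few actions. Describing a population by a few statistics is the basis of the approximation schemes for those games [DP15]. Telling anonymous players apart through exponentially small effects goes back to [CDO15]. That reduction can choose the payoff functions, whereas ours can choose only the priors and bids. The two models also differ in complexity: anonymous games with three actions have no FPTAS under the Exponential Time Hypothesis for PPAD [Liu26].

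Bimatrix games of constant rank also combine an FPTAS with PPAD-hardness [KT10, Meh14]. We reduce from the two-dimensional fixed point problem used in [Meh14].

### 1.3 Technical overview

**Communicating through ties.** Break ties by giving each bidder a uniform priority $t\in[0,1]$. A small change of strategies perturbs the winning probability at a given bid by a function of $t$. Each bidder observes an average of this function, with a weight that depends on her own probability of using that bid. Different probabilities give linearly independent averages. One bid can therefore carry many signals, at an exponential loss in strength.

We use two bids in this way, with bidders who relay signals between them, to evaluate an arbitrary acyclic circuit. Every relay also disturbs all the others. We order the signal strengths so that these disturbances can be cancelled by adjusting the value densities.

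**Closing the loop.** The outputs of the circuit are far weaker than its inputs. We therefore represent each of the two inputs by a bidder whose response to the echo of her own strategy is exactly neutral. Any nonzero output then pushes her to the end of her range, so equilibria correspond to fixed points.

**The algorithm.** Given the aggregate bid distribution, each bidder's equilibrium condition is strongly monotone in logarithmic quantile coordinates. We guess a constant number of statistics for each bid. The part of the aggregate that remains unknown has a weaker effect than this monotonicity, so an iteration recovers it.

## 2 Preliminary

**Notation.** We write $x=y\pm e$ for $|x-y|\le e$. The truncation of $x$ to $[-Y,Y]$ is $\mathsf T_Y(x)$. The norm $\|\cdot\|$ is Euclidean.

### 2.1 Model

There are $n\ge2$ bidders and bids $0=b_0<\dots<b_m\le1$. We call $b_k$ *level* $k$. The values lie in $[0,1]$ and are independent, with piecewise-constant densities given by rational numbers. A strategy is a nondecreasing map from values to bids that never exceeds the value.

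Let $G_j(k)$ be the probability that bidder $j$ bids at most $b_k$, with $G_j(-1)=0$. Conditioning on bidder $i$'s random priority $t$ shows that she wins at level $k$ with probability

$$\Gamma_i(k)=\int_0^1\prod_{j\ne i}\big((1-t)G_j(k-1)+tG_j(k)\big)\,dt. \tag{1}$$

Her *regret* for bidding $b_k$ at value $v$ is $\max_l(v-b_l)\Gamma_i(l)-(v-b_k)\Gamma_i(k)$. A profile is an *$\epsilon$-approximate BNE* if every bidder's expected regret is at most $\epsilon$. It is an *$\epsilon$-BNE* if her regret is at most $\epsilon$ at every value.

**Lemma 2.1** ([CP23, Lemma 2.4]). *An $\epsilon$-approximate BNE can be converted in polynomial time into a $(2n+10)\sqrt\epsilon$-BNE.*

The two notions are thus interchangeable in our theorems. Membership in PPAD is proved in [FGH+21].

## 3 PPAD-hardness

Section 3.1 replaces the auction by a piecewise-linear network. Section 3.2 constructs a network from a circuit, Section 3.3 analyzes it, and Section 3.4 completes the proof of Theorem 1.1.

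### 3.1 Linearizing the auction

A *network* has $n$ bidders and levels $0,\dots,10$. Bidder $j$ has *odds* $h_{j,k}\in[0,\infty]$ at level $k$, with $h_{j,0}=\infty$. They represent the ratio $G_j(k)/G_j(k-1)=1+h_{j,k}$.

Some pairs $v=(j,k)$ with $0\le k\le9$ are *variables*. We say that $v$ is owned by $j$ and lies at *cutoff* $k$, between levels $k$ and $k+1$. Its value $y_v$ represents a small relative change in $G_j(k)$. For all other pairs we put $y_{j,k}=0$. Each variable has a slope $\gamma_v>0$, an offset $o_v$ and a range $Y_v>0$.

Define

$$\theta_h(t)=\frac{(1+h)t}{1+ht},\qquad \theta_\infty=1,\qquad \psi_{j,k}=y_{j,k}\theta_{h_{j,k}}+y_{j,k-1}(1-\theta_{h_{j,k}}).$$

Let $\mathbb E_{i,k}$ denote expectation over $t\in[0,1]$ with density proportional to $\prod_{j\ne i}(1+h_{j,k}t)$. A factor with infinite odds is read as $t$. The *input* of the variable $(i,k)$ is the linear form

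$$I_{i,k}(y)=\mathbb E_{i,k}\Big[\sum_{j\ne i}\psi_{j,k}\Big]-\mathbb E_{i,k+1}\Big[\sum_{j\ne i}\psi_{j,k+1}\Big]. \tag{2}$$

By (1), this is the first-order change in $\ln(\Gamma_i(k)/\Gamma_i(k+1))$. An *$e$-solution* is a vector $y$ such that

$$y_v=\mathsf T_{Y_v}\big(\gamma_vI_v(y)+o_v\pm e\big)\quad\text{for every variable }v. \tag{3}$$

**Lemma 3.1 (Realization).** *Given a network with rational or infinite odds, rational remaining data, and $e>0$ in binary, one can construct in polynomial time an auction with eleven bids and an $\epsilon>0$ such that every $\epsilon$-BNE yields an $e$-solution in polynomial time. A bidder who owns $a$ variables has a density with $11+a$ nonzero pieces.*

The proof is in Appendix A.

### 3.2 Construction of the network

We use the following result, with the domain rescaled.

**Theorem 3.2** ([Meh14, DFS20]). *Let $F:[-1,1]^2\to[-1,1]^2$ be given by a circuit with rational constants, addition, multiplication by constants, maximum and minimum. It is PPAD-hard to find $x$ with $\|F(x)-x\|_\infty\le1/10$.*

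Scale the gate values into $[-1/2,1/2]$ and use $\max(a,b)=b+1+\mathsf T_1(a-b-1)$. The circuit then takes the form

$$g_1=x_1,\qquad g_2=x_2,\qquad g_i=\mathsf T_1\Big(a_{i0}+\sum_{1\le l<i}a_{il}g_l\Big)\quad(3\le i\le\ell),$$

with $g_{\ell-1}=(F_1(x)-x_1)/2$ and $g_\ell=(F_2(x)-x_2)/2$. After padding, $\ell\ge4$ and all coefficients have $\mathrm{poly}(\ell)$ bits.

**Parameters.** The construction has one small parameter $\tau$. The notation $O^*(\cdot)$ hides factors $2^{\mathrm{poly}(\ell)}$ that are independent of $\tau$. For functions of $t$, it refers to the supremum norm. We choose $\tau=2^{-\mathrm{poly}(\ell)}$ small enough to dominate all these factors.

Unless stated otherwise, a variable has offset $0$ and range $1/\tau$. All odds at levels $0$ and $10$ are infinite, and all other unspecified odds are zero.

**Ports.** We call the odds used at levels $4$ and $6$ *ports*. Let $J=\{2\ell+2,\dots,6\ell+1\}$, and let $J_0$ consist of its first $2\ell$ elements. Put

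$$\beta_{i,+}=2i,\qquad\beta_{i,-}=2i+1\qquad(i\ne2),$$

$$\alpha_{2,+}=2,\quad\alpha_{2,-}=3,\qquad \alpha_{i,+}=1+2i\tau^9,\quad\alpha_{i,-}=1+(2i+1)\tau^9\qquad(i\ge3).$$

Let $H=\{\alpha_{i,\pm}:i\ge3\}$ be the cluster of ports near $1$. In formulas about a bidder or port indexed by $\pm$, all signs $\pm$ and $\mp$ follow that index.

Some slopes below depend on vectors $\xi^1,\xi^2\in\mathbb R^{J_0}$ and $\xi_i^\downarrow,\xi_i^\uparrow\in\mathbb R^J$, which we choose in Section 3.3. Each will have coordinate sum zero and entries of absolute value at most $1/2$.

**Relay bidders.** For each $c\in J$ and each sign, there is a *down bidder* $(i,\pm,c)$ for every $i\ne1$ and an *up bidder* $(i,\pm,c)$ for every $i\ne2$. Each owns two variables.

| Bidder | Odds at levels $4,5,6$ | Variable at cutoff 4 | Variable at cutoff 5 |
|---|---|---|---|
| down | $c,\ \infty,\ \alpha_{i,\pm}$ | $w$, slope $\tau^3(1\pm\xi^\downarrow_{i,c})$ | $u$, specified in Section 3.4 |
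| up | $\beta_{i,\pm},\ 0,\ c$ | $p$, slope $\tau^3$ | $q$, slope $\tau^2(1\pm\xi^\uparrow_{i,c})$ |

The variables $u$ will hold scaled gate values.

**Terminal units.** There are two units, with separate bidders, and each has four stages. Unit 1 has its stages at cutoffs $0,1,2,3$ and is *attached* to level $4$. Unit 2 has its stages at cutoffs $9,8,7,6$ and is attached to level $6$. In unit 2 we negate the variables of stages 2 and 4, together with their inputs. This leaves (3) unchanged.

Unit $j$ has bidders $B_1,B_2,B_3$ and $(c,\pm)$ for $c\in J_0$. Bidder $(c,\pm)$ has odds $c$ at the attached level. She owns a stage-4 variable $z_{c,\pm}$ of slope $\tau^3(1\pm\xi^j_c)$. The other variables are as follows.

| Variable | Stage | Owner | Reference value | Twice its reference input |
|---|---|---|---|---|
| $x_j$ | 1 | $B_1$ | $4\ell+1$ | $1/4$ |
| $f_1$ | 1 | $B_2$ | $1/2$ | $4\ell+7/8$ |
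| $f_2$ | 2 | $B_3$ | $1/4$ | $3/2$ |
| $f_3$ | 2 | $B_1$ | $-1/8$ | $-1/2$ |
| $f_4$ | 3 | $B_3$ | $1-4\ell$ | $-1/8$ |
| $f_c$, $c\in J_0$ | 3 | $(c,-)$ | $2$ | $1/8$ |

To check the last column, let $S_a$ be the sum of the stage-$a$ variables owned by other bidders. In both units, (2) gives

$$2I=S_1-S_2,\qquad 2I=S_1-S_3,\qquad 2I=S_2-S_4 \tag{4}$$

at stages 1, 2 and 3 respectively. The last column evaluates (4) at the reference values with $z=0$.

We call $x_j$ the *terminal* and the variables $f$ *interior*. The slope of an interior variable is its reference value divided by its reference input, which is positive. The terminals are specified in Section 3.4.

### 3.3 Basic properties

Let $\Psi_k=\sum_j\psi_{j,k}$. At a level $k\in\{4,6\}$, put $\mu(t)=\prod_j(1+h_{j,k}t)$. Write $\langle\Psi\rangle_h$ for the average of $\Psi$ with weight $\mu(t)/(1+ht)$. This is $\mathbb E_{i,k}[\Psi]$ for a bidder with odds $h$, and we call it the *value of $\Psi$ at port $h$*. Every port of a level is shared by at least two bidders, so the quantities we need to compute are ratios of integrals of rational polynomials.

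**Lemma 3.3 (Terminal unit).** *Let $\chi=1/(8\ell+2)$. Fix the terminal $x$ and the stage-4 variables $z$ of a unit. The equations $y_v=\gamma_vI_v$ for its interior variables have a unique solution. At that solution, with $k$ the attached level,*

$$I_{z_{c,\pm}}=\pm\chi x-\langle\Psi_k\rangle_c+O^*(\|z\|),\qquad I_x=\frac{\chi x}{4}-\chi\sum_{c}(z_{c,+}-z_{c,-}). \tag{5}$$

*Proof.* By (4), the matrix $A$ of input coefficients among interior variables is skew-symmetric. Let $D$ be the diagonal matrix of their inverse slopes. Then $D-A$ has an inverse of polynomial norm.

For $z=0$, the solution is the reference vector times $2\chi x$. At the reference vector, bidder $(c,\pm)$ has $S_3=\pm1$. Her stage-4 input is $S_3/2-\langle\Psi_k\rangle_c+O^*(\|z\|)$. This proves the first formula and the first term of the second.

Let $\Sigma$ be diagonal, with entry $-1$ at stage 2 and $+1$ at stages 1 and 3. Then $\Sigma(D-A)$ is symmetric, and hence so is $\Sigma(D-A)^{-1}$. Let $a$ be the vector of coefficients of $x$ in the interior inputs. By (4), $I_x=a^\top\Sigma f$.

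Fix a stage-4 variable, and write its owner's $S_3/2$ as $b^\top f$. The variable enters the interior inputs with coefficient vector $-b$, and $\Sigma b=b$. Its coefficient in $I_x$ is therefore

$$-a^\top\Sigma(D-A)^{-1}b=-b^\top(D-A)^{-1}a=\mp\chi. \qquad\square$$

The ports in $H$ are very close together, so we describe the values there by moments. Let $Q_S(t)=\prod_{h\in S}(1+ht)$. The *moments* of $\Psi$ at level $6$ are

$$\int_0^1 t^a\,\Psi(t)\frac{\mu(t)}{Q_H(t)}\,dt,\qquad0\le a<|H|.$$

By partial fractions, the moments and the values at $H$ determine each other linearly. The map from values to moments has norm $O^*(\tau^{-18\ell})$, and its inverse has norm $O^*(1)$.

For a vector $\xi$ indexed by ports, let $\Theta[\xi]=\sum_c\xi_c(1-\theta_c)$.

**Lemma 3.4 (Interpolation).** *Fix level $4$ or $6$, and $J'\in\{J_0,J\}$. Prescribe values at a set $H'$ of integer ports of that level. At level $6$, also prescribe the moments. If there are fewer than $|J'|$ conditions, then they are met by $\Theta[\xi]$ for some $\xi\in\mathbb R^{J'}$ with sum zero. The vector $\xi$ is a polynomial-time computable linear function of the prescribed data, with operator norm $O^*(1)$.*

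*Proof.* At level $4$, read $H$ as empty. Let $N=|H|+|H'|$, and use a subset $S\subseteq J'$ of size $N+1$. Since $1-\theta_c=(1-t)/(1+ct)$, the functions $\Theta[\xi]$ with $\xi$ supported on $S$ and of sum zero are exactly

$$t(1-t)P(t)/Q_S(t),\qquad\deg P<N.$$

By partial fractions, the conditions amount to prescribing $\int t^a\Theta[\xi]\,\mu/(Q_HQ_{H'})$ for $a<N$. The map from the data to these integrals has norm $O^*(1)$, as does the map from $P$ to $\xi$. Indeed, the only residues needed are at integer ports, and these are at distance at least $1/2$ from every other port.

The resulting system for $P$ has the Gram matrix of $1,t,\dots,t^{N-1}$ under the weight $t(1-t)\mu/(Q_SQ_HQ_{H'})$. This weight is nonnegative and is at least $2^{-\mathrm{poly}(\ell)}$ on $[1/4,3/4]$. The least eigenvalue is therefore at least $2^{-\mathrm{poly}(\ell)}$, uniformly in $\tau$. $\square$

**Choice of slopes.** At level $6$, let $M(\Psi)$ list the moments of $\Psi$ and its values at $\alpha_{2,+}$ and $\alpha_{2,-}$. We introduce a number $\kappa>0$ and a list $\zeta$ of *controls*. The controls are vectors $\zeta_i$ of the same length as $M(\Psi)$ for all $i$, scalars $\zeta_i'$ for $i\ne1$, and scalars $\zeta_i''$ for $i\ne2$.

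Apply Lemma 3.4 as follows.

1. At level $4$, $\Theta[\xi^1]$ has value $\pm\kappa$ at $\beta_{1,\pm}$ and value $0$ at the other ports $\beta$.
2. At level $6$, $M(\Theta[\xi^2])=M^0+\zeta_2$. Here $M^0$ has zero moments and value $\mp\kappa$ at $\alpha_{2,\pm}$.

For $j=1,2$, let $c_j\in J_0$ maximize $|\xi^j_c|$ at $\zeta=0$. This maximum is at least $\kappa/|J_0|$.

3. At level $4$, $\Theta[\xi_i^\downarrow]$ has value $\zeta_i'$ at $c_1$ and, if $i\ge3$, value $\pm\kappa$ at $\beta_{i,\pm}$. Its value is $0$ at the other ports $\beta$ and at the rest of $J_0$.
4. At level $6$, $M(\Theta[\xi_i^\uparrow])=\zeta_i$. The value of $\Theta[\xi_i^\uparrow]$ is $\zeta_i''$ at $c_2$ and $0$ at the rest of $J_0$.

Items 1 and 2 impose $2\ell-2$ conditions each, and items 3 and 4 impose $4\ell-2$, so the lemma applies. Choose $\kappa=2^{-\mathrm{poly}(\ell)}$, independently of $\tau$, so that all entries of these vectors have absolute value at most $1/4$ at $\zeta=0$. The bound is then $1/2$ whenever $\|\zeta\|_\infty\le\sqrt\tau$.

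**Responses.** For each $1\le i\le\ell$ we define a vector $y^{(i)}$. First fix the terminals and the variables $u$. They are all zero, with these exceptions:

- for $i=1$, we set $x_1=1$;
- for $i=2$, we set $x_2=1$, and $u=\pm\tau^4$ for the down bidders $(2,\pm,c)$;
- for $i\ge3$, we set $u=\pm1$ for the down bidders $(i,\pm,c)$.

Then solve the linear equations $y_v=\gamma_vI_v(y)$ for all remaining variables.

All down bidders share the same expectation at level $5$, which we denote $\mathbb E^\downarrow$. Put $\Xi=\mathbb E^\downarrow[\Psi_5]-\Psi_6$. For a down bidder with port $\alpha$ at level $6$, equation (2) reads

$$I_u=\langle\Xi\rangle_\alpha-d_\alpha u,\qquad d_\alpha=\langle\theta_\alpha\rangle_\alpha\in[0,1]. \tag{6}$$

The next lemma says that each control governs its own output, up to a small error.

**Lemma 3.5 (Responses).** *For all complex $\zeta$ with $\|\zeta\|_\infty\le\sqrt\tau$, the vector $y^{(i)}$ is well defined and analytic in $\zeta$. At $y^{(i)}$,*

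$$
\begin{aligned}
M(\Xi)&=A_i\tau^8\big(\zeta_i+O^*(\tau)\big)&&(i\ne2),\\
M(\Xi)&=-2\chi\tau^3\big(M^0+\zeta_2+O^*(\tau)\big)&&(i=2),\\
I_{x_1}&=A'\tau^6\big(\zeta_i'+O^*(\tau)\big)&&(i\ge3),\\
I_{x_1}&=A'\tau^{10}\big(\zeta_2'+O^*(\tau)\big)&&(i=2),\\
I_{x_2}&=A_i''\tau^{11}\big(\zeta_i''+O^*(\tau)\big)&&(i\ne2),\\
I_{x_i}&=\chi/4+O^*(\tau^3)&&(i=1,2).
\end{aligned}
$$

*The rational numbers $A_i,A',A_i''$ are computable in polynomial time and do not depend on $\zeta$. They and their inverses are $O^*(1)$.*

*Proof.* Eliminate the interior variables by Lemma 3.3. Let $W,P,Q$ be the largest absolute values of the variables $w,p,q$, and let $Z_j$ be that of the variables $z$ in unit $j$.

Let $U$ be the supremum norm of the contribution of the variables $u$ to $\Psi_6$. For $i\ge3$ this contribution is $|J|(\theta_{\alpha_{i,-}}-\theta_{\alpha_{i,+}})$, so $U=O^*(\tau^9)$. For $i=2$ we have $U=O^*(\tau^4)$, and for $i=1$ we have $U=0$.

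The variables $u$ sum to zero, and down bidders have infinite odds at level $5$. Therefore

$$\Psi_5=(1-t)\sum p+t\sum q,\qquad\Psi_4=O^*(Z_1+W+P),\qquad\Psi_6=O^*(Z_2+Q+U). \tag{7}$$

Let $\rho=1/(n_\downarrow+2)$, where $n_\downarrow$ is the number of down bidders. This is the expectation of $1-t$ at level $5$ for an up bidder. Since a bidder's own variables are excluded from (2),

$$
\begin{aligned}
I_w&=u+O^*(Z_1+W+P+Q),\\
I_p&=\langle\Psi_4\rangle_\beta+O^*(P+Q),\\
I_q&=\rho\Big(\sum p-p\Big)+O^*(Z_2+Q+U).
\end{aligned} \tag{8}
$$

Here $u$, $\beta$ and the single term $p$ belong to the bidder in question.

Multiply the first formula of (5), and (8), by the slopes. Every unknown now appears on the right with coefficient $O^*(\tau^2)$. The system thus has a unique solution, which is analytic in $\zeta$. The same relations give the following $O^*$ bounds.

| | $Z_1$ | $W$ | $P$ | $Q$ | $Z_2$ |
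|---|---|---|---|---|---|
| $i=1$ | $\tau^3$ | $\tau^6$ | $\tau^6$ | $\tau^8$ | $\tau^{11}$ |
| $i=2$ | $\tau^{10}$ | $\tau^7$ | $\tau^8$ | $\tau^5$ | $\tau^3$ |
| $i\ge3$ | $\tau^6$ | $\tau^3$ | $\tau^6$ | $\tau^8$ | $\tau^{11}$ |

The last claim of the lemma follows from (5). For the other claims we identify the leading terms.

*Level 4.* If $i=1$, unit 1 has $z_{c,\pm}=\pm\chi\tau^3(1\pm\xi_c^1)+O^*(\tau^6)$. If $i\ge3$, the down bidders of index $i$ have $w=\pm\tau^3(1\pm\xi^\downarrow_{i,c})+O^*(\tau^6)$, and all other $w$ are $O^*(\tau^6)$. If $i=2$, the same statement about $w$ holds with $\tau^7,\tau^8$ in place of $\tau^3,\tau^6$. Summing over both signs and using $\sum_c\xi_c=0$ gives

$$
\Psi_4=\begin{cases}
2\chi\tau^3\Theta[\xi^1]+O^*(\tau^6)&(i=1),\\
-2\tau^7\Theta[\xi_2^\downarrow]+O^*(\tau^8)&(i=2),\\
-2\tau^3\Theta[\xi_i^\downarrow]+O^*(\tau^6)&(i\ge3).
\end{cases} \tag{9}
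$$

*Level 6, for $i\ne2$.* Put $a=2\chi\kappa$ if $i=1$, and $a=-2\kappa$ otherwise. By (8) and (9), the up bidders of index $i$ have $p=\pm a\tau^6+O^*(\tau^9)$, and all other $p$ are $O^*(\tau^9)$. Hence $\sum p=O^*(\tau^9)$.

By (8) again, the up bidders of index $i$ have

$$q=\mp\rho a\tau^8(1\pm\xi^\uparrow_{i,c})+O^*(\tau^{10}),$$

and all other $q$ are $O^*(\tau^{10})$. Since $\xi_i^\uparrow$ has sum zero, $\sum q=O^*(\tau^{10})$. It follows that

$$\Psi_5=O^*(\tau^9),\qquad\Psi_6=-2\rho a\tau^8\Theta[\xi_i^\uparrow]+O^*(\tau^9). \tag{10}$$

This proves the first claim, with $A_i=2\rho a$.

*Level 6, for $i=2$.* Unit 2 has $z_{c,\pm}=\pm\chi\tau^3(1\pm\xi_c^2)+O^*(\tau^6)$. Under our sign convention, this variable contributes $-z_{c,\pm}\theta_c$ to $\Psi_6$. Thus $\Psi_6=2\chi\tau^3\Theta[\xi^2]+O^*(\tau^4)$, while $\Psi_5=O^*(\tau^5)$. This proves the second claim.

*Terminals.* If $x_j=0$ and unit $j$ is attached to level $k$, then (5) gives

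$$I_{x_j}=2\chi\tau^3\sum_{c\in J_0}\xi_c^j\langle\Psi_k\rangle_c+O^*(\tau^3Z_j).$$

Substitute (9) or (10). By items 3 and 4, only the port $c_j$ contributes to the leading term. For $j=2$, replacing $\xi^2_{c_2}$ by its value at $\zeta=0$ changes $\xi^2_{c_2}\zeta_i''$ by $O^*(\tau)$. This proves the remaining three claims. $\square$

### 3.4 Reduction from two-dimensional fixed points

Let $\delta=\tau^{18\ell+11}$. Put $\delta_1=\delta_2=1$ and $\delta_i=\delta^i$ for $i\ge3$. Gate $i$ will be represented at scale $\delta_i$. Let $\sigma=\tau/(2\chi\kappa)=O^*(\tau)$.

**Lemma 3.6 (Cancellation).** *Given $e>0$ in binary, one can compute in polynomial time rational controls with $\|\zeta\|_\infty\le\sqrt\tau$ for which the following hold up to additive error $e$ at every $y^{(l)}$.*

1. *For $i\ge3$, $\sigma\langle\Xi\rangle_{\alpha_{i,\pm}}$ equals $\pm a_{il}\delta_i/\delta_l$ if $l<i$, and equals $0$ otherwise.*
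2. *$\sigma\langle\Xi\rangle_{\alpha_{2,\pm}}$ equals $\pm\tau^4$ if $l=2$, and equals $0$ otherwise.*
3. *For $j\in\{1,2\}$ with $j\ne l$, $I_{x_j}$ equals $\tau^{13}$ if $l=\ell-2+j$, and equals $0$ otherwise.*

*Proof.* Express the exact requirements in terms of $M(\Xi)$ and divide by the leading factors in Lemma 3.5. The term $M^0$ supplies the nonzero values in item 2. We obtain a system

$$\zeta+E(\zeta)=\zeta^\sharp,$$

where $E$ is analytic and $O^*(\tau)$ on the complex polydisc of radius $\sqrt\tau$.

The entries of $\zeta^\sharp$ coming from item 1 are $O^*(\delta\tau^{-1}\tau^{-18\ell}\tau^{-8})=O^*(\tau^2)$. Those from item 3 are also $O^*(\tau^2)$.

By Cauchy's estimates, $E$ is $O^*(\sqrt\tau)$-Lipschitz on the polydisc of half the radius. Hence $\zeta\mapsto\zeta^\sharp-E(\zeta)$ maps the real cube of radius $\sqrt\tau/2$ into itself and is a contraction with factor at most $1/2$. Evaluating it requires solving rational linear systems of polynomial size. Iterating with rounding gives accuracy $e$ in time polynomial in $\ell$ and $\log(1/e)$. $\square$

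We can now specify the remaining variables.

- The variable $u$ of a down bidder $(i,\pm,c)$ with port $\alpha$ has slope $\sigma/(1-\sigma d_\alpha)$. For $i\ge3$, it has offset $\pm\delta_ia_{i0}/(1-\sigma d_\alpha)$ and range $\delta_i$.
- The terminal $x_j$ has range $1$ and slope $1/I_{x_j}(y^{(j)})$. By Lemma 3.5, this slope is positive and of order $\ell$.

Neither choice affects the vectors $y^{(i)}$.

*Proof of Theorem 1.1.* Let $y$ be an $e$-solution, and let $x=(x_1,x_2)$ be its terminal values. Evaluate the circuit at $x$ and define

$$y^\circ=\sum_{i=1}^\ell\delta_i\,g_i(x)\,y^{(i)}.$$

This vector has the same terminal values as $y$.

We first show that $y^\circ$ satisfies (3), with error $O^*(e)$, at every nonterminal variable. For variables other than $u$, this follows from linearity, since their values are $O^*(1)$ and lie within their ranges.

For a variable $u$ of index $i\ge3$, put $s=\pm\delta_i(a_{i0}+\sum_{1\le l<i}a_{il}g_l)$. Its value in $y^\circ$ is $u=\mathsf T_{\delta_i}(s)$. By (6) and Lemma 3.6, the argument of the truncation in (3) is

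$$u+\frac{s-u}{1-\sigma d_\alpha}+O^*(e).$$

Without the error term this truncates to $u$, because $s-u$ is zero or points out of the range. The same computation with $s=u=\pm\tau^4x_2$ handles index $2$.

Next we bound $\Delta=y-y^\circ$. Any truncation satisfies $(\mathsf Ta-\mathsf Tb)^2\le(\mathsf Ta-\mathsf Tb)(a-b)$. All inverse slopes are $O^*(\tau^{-3})$, so

$$\sum_v\frac{\Delta_v^2}{\gamma_v}\le\sum_v\Delta_vI_v(\Delta)+O^*(e\tau^{-3})\|\Delta\|.$$

Split $\Delta$ into its interior part $\Delta'$ and the rest $\Delta''$. It vanishes at the terminals. The input coefficients among interior variables are skew-symmetric, so the sum on the right is at most $O^*(1)\|\Delta''\|\|\Delta\|$. Interior slopes are $O^*(1)$, and all other nonterminal slopes are $O^*(\tau)$. The left side therefore absorbs that sum, and $\|\Delta\|=O^*(e\tau^{-3})$.

By item 3 of Lemma 3.6, equation (3) at the terminal $x_j$ now reads

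$$x_j=\mathsf T_1\Big(x_j+\tfrac12\gamma_{x_j}\tau^{13}\delta_{\ell-2+j}\big(F_j(x)-x_j\big)+O^*(e\tau^{-3})\Big).$$

Take $e=\tau^{17}\delta^\ell$. If $|x_j|<1$, this gives $|F_j(x)-x_j|=O^*(\tau)$. If $x_j=1$, it gives $F_j(x)-x_j\ge-O^*(\tau)$, and we also have $F_j(x)\le x_j$. The case $x_j=-1$ is symmetric.

So $x$ solves the problem of Theorem 3.2. The network has $O(\ell^2)$ bidders, each with at most two variables, and all its numbers have polynomially many bits. Lemmas 3.1 and 2.1 finish the proof. $\square$

## 4 FPTAS

We prove Theorem 1.2 in four steps. We fix a regularized equilibrium, separate the bidders' conditions, guess a few statistics of that equilibrium, and recover it by iteration. Notation from Section 3 is no longer in force.

Assume $\epsilon\le1/2$, and let $L=\ln(10/\epsilon)$ and $\alpha=\epsilon/(10L)$. In this section, "polynomial" means polynomial in $nm/\epsilon$.

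**Step 1: Regularizing the equilibrium.** Let $F_i$ and $v_i$ be bidder $i$'s distribution and quantile functions. Define the compact convex set

$$K_i=\{y:\ -L\le y_0\le\dots\le y_m=0,\ \ e^{y_{k-1}}\ge F_i(b_k)\text{ for }1\le k\le m\}.$$

Put $y_{-1}=-L$ and $d_k(y)=y_k-y_{k-1}$. A point of $K_i$ describes a strategy: bid $b_k$ at quantiles in $(e^{y_{k-1}},e^{y_k}]$, and bid $0$ at quantiles up to $e^{-L}$. Thus $G_i(k)=e^{y_k}$. Let

$$V_i(y)=\sum_{k=0}^m\int_{y_{k-1}}^{y_k}\ln\big(v_i(e^z)-b_k+\epsilon/10\big)\,dz.$$

For $k<l$, the ratio $(v-b_l+\epsilon/10)/(v-b_k+\epsilon/10)$ increases in $v\ge b_l$. So $V_i$ is a sum of concave functions of single coordinates on $K_i$. It has a polynomial Lipschitz constant.

Call $y\in K_i$ an *$\omega$-response* to $a\in\mathbb R^{m+1}$ if it maximizes $V_i(y)+d(y)\cdot a$ over $K_i$ up to error $\omega$.

**Lemma 4.1.** *There is a profile $y^*$, with increments $d^*$ and winning probabilities $\Gamma^*$, in which each $y_i^*$ is a $0$-response to*

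$$a^*_{i,k}=\ln\Gamma_i^*(k)-\alpha d^*_{i,k}.$$

*Every profile in $\prod_iK_i$ with $\|d-d^*\|\le\epsilon/(10n(m+1)^2)$ is an $(\epsilon/2)$-approximate BNE.*

*Proof.* Existence follows from Kakutani's theorem.

By the monotonicity of the ratio above, the largest maximizer of $\ln(v-b_k+\epsilon/10)+a^*_{i,k}$ over $b_k\le v$ is nondecreasing in $v$. Pointwise maximization is therefore feasible in $K_i$, and $y_i^*$ achieves it at almost every quantile above $e^{-L}$. At such a quantile, the chosen level $k$ satisfies

$$(v-b_k+\epsilon/10)\Gamma_i^*(k)\ge e^{-\alpha L}\max_l(v-b_l)\Gamma_i^*(l).$$

The regret there is at most $2\epsilon/10$. The remaining quantiles have mass $\epsilon/10$.

Under the stated perturbation, the probability that any bid changes is at most $\epsilon/10$. This adds at most $2\epsilon/10$ to the expected regret. $\square$

**Step 2: Separating the bidders.** Write $x(d)=1-e^{-d}$ and $x^*_{j,k}=x(d^*_{j,k})$. For a positive function $\mu$ on $[0,1]$, let $\mathbb E_\mu$ denote expectation with density proportional to $\mu$. Define

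$$\phi(\mu,d)=\ln\mathbb E_\mu\Big[\frac1{1-sx(d)}\Big].$$

Given numbers $C_0,\dots,C_m$ and functions $\mu_1,\dots,\mu_m$, define a map on a single bidder's strategies by

$$a_k(y)=C_k-y_k+\phi(\mu_k,d_k)-\alpha d_k, \tag{11}$$

where the term $\phi$ is omitted for $k=0$.

Substituting $s=1-t$ in (1) shows that (11) gives $a_i^*$ at $y_i^*$ when

$$\mu_k^*(s)=\prod_j(1-sx^*_{j,k}),\qquad C_k^*=\sum_jy^*_{j,k}+\ln\int_0^1\mu_k^*,\qquad C_0^*=\sum_jy^*_{j,0}-\ln n.$$

These data are common to all bidders, and $|C_k^*|\le n(L+1)$.

Say that $\mu$ *decays at rate* $P\ge0$ if $e^{Ps}\mu(s)$ is nonincreasing. Its distribution is then stochastically dominated by the one with density proportional to $e^{-Ps}$ on $[0,1]$.

**Lemma 4.2 (Strong monotonicity).** *Suppose each $\mu_k$ decays at rate $P_k$. Let $\lambda_0=\alpha$ and $\lambda_k=\alpha+\min(1,P_k)/13$ for $k\ge1$. Then for $y,y'\in K_i$ with increments $d,d'$,*

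$$(d-d')\cdot\big(a(y)-a(y')\big)\le-\sum_k\lambda_k(d_k-d_k')^2.$$

*Proof.* Fix a level $k\ge1$ and drop its index. The derivative $\partial\phi/\partial d$ is the mean of $u=s(1-x)/(1-sx)$ under the weight $\mu(s)/(1-sx)$. The variable $u\in[0,1]$ has density proportional to

$$\frac{\mu(s(u))}{1-x+xu},\qquad s(u)=\frac{u}{1-x+xu}.$$

Since $s'(u)\ge1-x$, this density decays at rate $P(1-x)+x\ge p$, where $p=\min(1,P)$. Hence

$$\frac{\partial\phi}{\partial d}\le\frac1p-\frac1{e^p-1}\le\frac12-\frac p{13},$$

where the middle expression is read as $1/2$ at $p=0$.

Now let $\Delta=y-y'$. It remains to check that the terms $-y_k$, together with the halves just obtained, contribute a nonpositive amount. Their contribution telescopes:

$$-\Delta_0^2-\sum_{k=1}^m(\Delta_k-\Delta_{k-1})\frac{\Delta_k+\Delta_{k-1}}2=-\frac{\Delta_0^2}2\le0,$$

because $\Delta_m=0$. $\square$

**Step 3: Guessing the statistics.** Let $r=2500^2$, and let $\omega$ be a sufficiently small inverse polynomial. For each level $k\ge1$, we guess a set $T_k$ of $\min(r,n)$ bidders with the largest increments $d^*_{j,k}$. We also guess the following numbers, rounded up to multiples of $\omega$:

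- $d^*_{j,k}$ for $j\in T_k$, with rounded value $\bar d_{j,k}$;
- $\sum_{j\notin T_k}x^*_{j,k}$, with rounded value $S_k$;
- $C_k^*$, including $k=0$, with rounded value $C_k$.

There are $(nm/\epsilon)^{O(m)}$ guesses, and the algorithm tries them all. We analyze the correct one. Put

$$\bar x_{j,k}=x(\bar d_{j,k}),\qquad P_k=S_k+\sum_{j\in T_k}\bar x_{j,k},\qquad\eta_k=\min_{j\in T_k}\bar x_{j,k}.$$

If $n>r$, then $r\eta_k\le P_k$. The vector $(x^*_{j,k})_{j\notin T_k}$ therefore has entries at most $\eta_k$ and norm at most $P_k/\sqrt r$.

Given any profile of increments $d$, take the vector $(x(d_{j,k}))_{j\notin T_k}$, cap its entries at $\eta_k$, and project it onto the ball of radius $P_k/\sqrt r$ about the origin. Call the result $\hat x$. Neither operation increases the distance to the true vector. Define

$$\mu_k[d](s)=e^{-sS_k}\prod_{j\in T_k}(1-s\bar x_{j,k})\prod_{j\notin T_k}(1-s\hat x_j)e^{s\hat x_j}.$$

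Each factor in the last product is nonincreasing in $s$. Thus $\mu_k[d]$ decays at rate $P_k$ for every $d$.

**Lemma 4.3 (Weak dependence).** *For every bidder $i$ and level $k\ge1$,*

$$\big|\phi(\mu_k[d],d^*_{i,k})-\phi(\mu_k^*,d^*_{i,k})\big|\le\frac{96\,x^*_{i,k}P_k}{\sqrt r\,(1+P_k)^2}\,\|d_{\cdot,k}-d^*_{\cdot,k}\|+2(r+1)\omega.$$

*Proof.* Drop the index $k$. The functions $\ln\mu[d^*]$ and $\ln\mu^*$ differ by at most $(r+1)\omega$. This accounts for the last term and settles the case $n\le r$.

For $n>r$, move along the segment from $(x_j^*)_{j\notin T}$ to $\hat x$, and let $\mu$ be the corresponding function. The derivative of $\ln(1-sx)+sx$ in $x$ is $-s^2x/(1-sx)$. By Cauchy–Schwarz, the derivative $D(s)$ of $\ln\mu(s)$ along the segment satisfies

$$|D(s)|\le\frac{\Lambda s^2}{1-s\eta},\qquad\Lambda=\frac P{\sqrt r}\|d-d^*\|.$$

The derivative of $\phi(\mu,d_i^*)$ is $\mathbb E_{\mu'}D-\mathbb E_\mu D$, where $\mu'=\mu/(1-sx_i^*)$.

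Let $\nu$ be $\mu$ or $\mu'$, and put $\tilde\nu=\nu/(1-s\eta)$. We have divided $\mu$ by at most two factors of the form $1-sx$. Pair each with a distinct factor $1-s\bar x_j$ having $j\in T$ and $\bar x_j\ge x$, using $j=i$ for $x_i^*$ when $i\in T$. The paired ratios are nonincreasing, so $\tilde\nu$ decays at rate $\max(0,P-2)$.

It follows that $\mathbb E_{\tilde\nu}s\le1/2$ and $\mathbb E_{\tilde\nu}s^2\le1/3$. For $P\ge5$ we also have $\mathbb E_{\tilde\nu}s^2\le2/(P-2)^2$. In all cases,

$$\mathbb E_\nu|D|\le\Lambda\frac{\mathbb E_{\tilde\nu}s^2}{\mathbb E_{\tilde\nu}[1-s\eta]}\le\frac{24\Lambda}{(1+P)^2}.$$

If $x_i^*\ge1/2$, add the bounds for $\mu$ and $\mu'$. Otherwise, the ratio of the normalized densities of $\mu'$ and $\mu$ is $1\pm2x_i^*$, so the derivative has absolute value at most $2x_i^*\,\mathbb E_\mu|D|$. Both cases give the bound $96x_i^*\Lambda/(1+P)^2$. $\square$

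**Step 4: Iterating.** Start from the profile in which everyone bids $0$. Given the current increments $d$, let $a$ be the map (11) with data $C_k$ and $\mu_k[d]$. For each bidder separately, find $y_i^+\in K_i$ that is an $\omega$-response to $a(y_i^+)$. These points form the next profile, with increments $d^+$.

A point that is a $0$-response to its own image exists by Kakutani's theorem. The functions involved have polynomial Lipschitz constants, and numerical integration evaluates them to inverse-polynomial accuracy. We can therefore find $y_i^+$ by searching a grid of inverse-polynomial mesh in the coordinates $e^{y_k}$, both for the candidate and for its best deviation. Rounding these coordinates up preserves membership in $K_i$. One iteration takes $(nm/\epsilon)^{O(m)}$ operations.

Let $\|d\|_\lambda^2=\sum_{i,k}\lambda_kd_{i,k}^2$, with $\lambda_k$ as in Lemma 4.2.

**Lemma 4.4 (Convergence).** *For the correct guess,*

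$$\|d^+-d^*\|_\lambda\le\tfrac12\|d-d^*\|_\lambda+O\big(\omega\sqrt{nm/\alpha}+\sqrt{n\omega}\big).$$

*Proof.* Add the optimality inequalities for $y_i^+$ and $y_i^*$. The terms $V_i$ cancel, leaving

$$(d_i^+-d_i^*)\cdot\big(a(y_i^+)-a_i^*\big)\ge-\omega.$$

Put $E_i=a(y_i^*)-a_i^*$. Summing over bidders and applying Lemma 4.2 gives

$$\|d^+-d^*\|_\lambda^2\le(d^+-d^*)\cdot E+n\omega. \tag{12}$$

We have $\sum_i(x^*_{i,k})^2\le P_k$ and $P_k^{3/2}/(1+P_k)^2\le\min(1,P_k)\le13\lambda_k$. Also $96\cdot13/\sqrt r<1/2$. Lemma 4.3 therefore yields

$$\|E_{\cdot,k}\|\le\tfrac12\lambda_k\|d_{\cdot,k}-d^*_{\cdot,k}\|+O(\omega\sqrt n).$$

This also holds for $k=0$, where only the rounding of $C_0^*$ contributes. Apply Cauchy–Schwarz in (12), using $\lambda_k\ge\alpha$. $\square$

*Proof of Theorem 1.2.* For a small enough inverse polynomial $\omega$, Lemma 4.4 shows that $O(\log(nm/\epsilon))$ iterations under the correct guess reach the neighborhood in Lemma 4.1. Run that many iterations for every guess.

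Using (1), estimate the largest expected regret of each final profile to within $\epsilon/4$, and output the profile with the smallest estimate. Some candidate has regret at most $\epsilon/2$, so the output is an $\epsilon$-approximate BNE. The total number of operations is $(nm/\epsilon)^{O(m)}$. $\square$

## A Missing proof from Section 3

*Proof of Lemma 3.1.* We choose small numbers $\omega$, $\varrho$ and $\epsilon$, in that order. Each has polynomially many bits. Let $Y=\max_vY_v$.

**Base probabilities.** For $k\ge1$, let $r_{j,k}$ be $1/(1+h_{j,k})$ truncated to $[\omega,1-\omega]$, and let $r_{j,0}=0$. Define $\hat G_j(10)=1$ and $\hat G_j(k-1)=r_{j,k}\hat G_j(k)$. Every level has mass at least $\omega^{10}$ under $\hat G_j$.

Let $\tilde I$ be the inputs (2) for the modified odds. With $f_l=t+(1-t)r_{l,k}$, their coefficients are formed from the numbers

$$\mathbb E_{i,k}[\theta_{h_{j,k}}]=\frac{\int_0^1t\prod_{l\ne i,j}f_l\,dt}{\int_0^1\prod_{l\ne i}f_l\,dt}.$$

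The denominator is at least $1/n$, so the coefficients of $\tilde I$ and $I$ differ by $\mathrm{poly}(n)\,\omega$. Choose $\omega$ so that $\gamma_v|\tilde I_v(y)-I_v(y)|\le e/2$ for all $v$ whenever $\|y\|_\infty\le Y$.

Suppose $G_j(k)=\hat G_j(k)(1+\varrho y_{j,k})$. Each factor in (1) is then its base value times $1+\varrho\psi_{j,k}$. For a variable $v=(i,k)$, the ratio $R_v=\Gamma_i(k)/\Gamma_i(k+1)$ therefore satisfies

$$R_v=\hat R_v\big(1+\varrho\tilde I_v(y)+O(n^2Y^2\varrho^2)\big), \tag{13}$$

where $\hat R_v$ is its base value.

**Bids.** Let $\lambda=\frac12(\omega^{10}/2)^n$. Take $b_0=0$ and $b_k=(\lambda/8)^{11-k}$ for $1\le k\le10$. We write $b_{11}=1$, although it is not a bid.

We use one observation. Suppose everyone bids $0$ with probability at least $\omega^{10}/2$, and some $j\ne i$ bids in $[b_l,b_k]$ with probability at least $\omega^{10}/2$, where $l<k$. Then

$$\Gamma_i(k)-\Gamma_i(l)\ge\lambda. \tag{14}$$

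Indeed, when $j$ bids in that interval and the other opponents bid $0$, moving from $b_l$ to $b_k$ raises $i$'s chance of winning by at least $1/2$.

At ratio $R$, a bidder is indifferent between levels $k$ and $k+1$ at the value

$$\nu_k(R)=\frac{b_{k+1}-Rb_k}{1-R}.$$

By (14), $\hat R_v\le1-\lambda$. Hence $b_{k+1}<\nu_k(\hat R_v)\le b_{k+2}/8$.

**Value distributions.** For each variable $v=(i,k)$, give bidder $i$ a *flexible piece*. For $z\in[-Y_v,Y_v]$, her value at quantile $\hat G_i(k)(1+\varrho z)$ is

$$\nu_k(\hat R_v)+\varrho\,\hat R_v\,\nu_k'(\hat R_v)\,\frac{z-o_v}{\gamma_v}. \tag{15}$$

For small $\varrho$, these values lie in $(b_{k+1},b_{k+2}/2)$.

Her remaining quantiles in $(\hat G_i(k-1),\hat G_i(k)]$ form the *anchor* of level $k$. Spread them uniformly over the values $[b_{k+1}/2,\,3b_{k+1}/4]$. For small $\varrho$, every anchor has mass at least $\omega^{10}/2$. The flexible piece at cutoff $k$ lies between the anchors of levels $k$ and $k+1$. This defines a density with the stated number of pieces.

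**Equilibria.** Consider an $\epsilon$-BNE with $\epsilon<b_1$. No overbidding forces anchors of level $k$ to bid at most $b_k$. In particular, anchors of level $0$ bid $0$.

For $k\ge1$, let $b_l$ be the lowest bid used by any anchor type of level $k$, over all bidders. If $l<k$, then (14) applies to a bidder using it. That type gains at least $\lambda b_{k+1}/2-b_k=3b_k>\epsilon$ by switching to $b_k$, a contradiction.

So every anchor bids at its own level. By monotonicity, a flexible type at cutoff $k$ bids $b_k$ or $b_{k+1}$. Thus $G_i(k)=\hat G_i(k)(1+\varrho y_{i,k})$ for a vector $y$ that can be read from the equilibrium. It satisfies $|y_v|\le Y_v$ and vanishes outside the variables.

By (14), flexible types with value below $\nu_k(R_v)-\epsilon/\lambda$ bid $b_k$, and those with value above $\nu_k(R_v)+\epsilon/\lambda$ bid $b_{k+1}$. Comparing with (15) gives

$$y_v=\mathsf T_{Y_v}\left(o_v+\gamma_v\,\frac{\nu_k(R_v)-\nu_k(\hat R_v)\pm\epsilon/\lambda}{\varrho\,\hat R_v\,\nu_k'(\hat R_v)}\right).$$

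By (13) and Taylor's theorem, the argument equals $o_v+\gamma_v\tilde I_v(y)$ up to error $K(\varrho+\epsilon/\varrho)$. Here $K$ is at most exponential in a polynomial of the input length and does not depend on $\varrho$ or $\epsilon$. Choose $\varrho$ and then $\epsilon$ to make this error at most $e/2$. Then $y$ is an $e$-solution. $\square$
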